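\documentclass[a4paper,11pt]{amsart}
\usepackage[british]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true,allcolors=purple]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\oR}{\overline{\mathbf{R}}}
\newcommand{\sVect}{\mathbf{sVect}}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\Disc}{\mathbf{Disc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
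\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\title[The Mumford conjecture with TQFT coefficients]{The Mumford conjecture with coefficients in a 3-dimensional TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the stable cohomology of mapping class groups with coefficients in the Reshetikhin--Turaev theory of an arbitrary anomaly-free modular tensor category over $\C$. In a range of degrees which grows linearly with the genus, only the invariant vectors contribute, so the cohomology is free over the Miller--Morita--Mumford classes. It follows that the quantum representations of every modular tensor category, unitary or not, are infinitesimally rigid in large genus.
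\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once-extended 3-dimensional topological quantum field theories (TQFTs) are now classified. By work of Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} and of Lim \cite{LimA,LimB}, the simple linear representations of the half-signature bordism bicategory are the Reshetikhin--Turaev theories of modular tensor categories. The oriented theories are those whose anomaly $p_+/p_-$ is $1$. One would now like to know what is true of all these theories.

Their most studied output is the family of \emph{quantum representations}. The mapping class group $\Gamma_g$ of a closed surface of genus $g$ acts projectively on the state space $V_g$, and it acts linearly if the anomaly is $1$. The anomaly is governed by the cohomology of $\Gamma_g$ with trivial coefficients, which is well understood in large genus. It stabilises by Harer's theorem \cite{Harer}, and Madsen and Weiss \cite{MW} proved Mumford's conjecture that the stable cohomology is $\C[\kappa_1,\kappa_2,\ldots]$.

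Much less is known when the coefficients are the quantum representations themselves. In degree one, this includes the question of whether $V_g$ can be deformed. Ocneanu rigidity \cite{ENO} says that a modular tensor category has no deformations, but it does not apply to the representation attached to a single surface.

In this paper, we determine this cohomology in large genus, in every degree and for every theory.

\begin{thmA}[Theorem \ref{thm:closed}]\label{thmA:closed}
Let $\cC$ be a modular tensor category over $\C$ with anomaly $1$. There is a constant $c$, depending only on $\cC$, such that the natural map
\[
H^k(\Gamma_g;\C)\otimes V_g^{\Gamma_g}\longrightarrow H^k(\Gamma_g;V_g)
\]
is an isomorphism whenever $g\ge c(k+1)$. In this range, $H^*(\Gamma_g;V_g)$ is therefore $\C[\kappa_1,\kappa_2,\ldots]\otimes V_g^{\Gamma_g}$.
\end{thmA}

We make no assumption of unitarity, of irreducibility or of finite image. We also prove a version for surfaces with one boundary circle carrying an arbitrary label (Theorem \ref{thm:boundary}), and a version for the half-signature extension of $\Gamma_g$ which allows any anomaly (Corollary \ref{cor:half}). Applying Theorem \ref{thmA:closed} to $\cC\boxtimes\cC^{\mathrm{rev}}$ answers the deformation question in large genus.

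\begin{thmA}[Corollary \ref{cor:rigid}]\label{thmA:rigid}
For every modular tensor category over $\C$, we have $H^1(\Gamma_g;\End V_g)=0$ for all sufficiently large $g$. In particular, the representation $\Gamma_g\to PGL(V_g)$ is rigid.
\end{thmA}

Applying it to Dijkgraaf--Witten theory gives Mumford's conjecture for the moduli spaces of unramified covers with a fixed finite group.

\begin{thmA}[Corollary \ref{cor:covers}]\label{thmA:covers}
For every finite group $G$ there is a constant $c$ with the following property. If $\Gamma_\rho\le\Gamma_g$ is the stabiliser of the conjugacy class of a homomorphism $\rho:\pi_1(\Sigma_g)\to G$, then $H^k(\Gamma_g;\C)\to H^k(\Gamma_\rho;\C)$ is an isomorphism for $g\ge c(k+1)$.
\end{thmA}

Our argument does not give an explicit value of $c$, and it says nothing about small genus.

\subsection{Twisted cohomology of mapping class groups}

We first describe the closest earlier results. Looijenga \cite{Loo} computed the stable cohomology with coefficients in algebraic representations of the symplectic group. There, non-trivial representations do contribute, in contrast to Theorem \ref{thmA:closed}. Putman \cite{PutLevel} proved that the level subgroups of $\Gamma_g$ have the same stable rational cohomology as $\Gamma_g$. This covers the representations factoring through a congruence quotient of the symplectic group. He also proved homological stability for the stabilisers of homomorphisms to a finite group \cite{PutPartial}, a setting which goes back to Dunfield and Thurston \cite{DT}. The group completion in that setting is known by work of Galatius and Randal-Williams \cite{GRW}. For braid groups, the analogous problem is the subject of the work on Hurwitz spaces by Ellenberg, Venkatesh and Westerland \cite{EVW} and by Landesman and Levy \cite{LL}.

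For quantum representations with infinite image, the results known to us are in degree at most one. Godfard \cite{God} proved rigidity for the $SO(3)$ representations at prime level, using Ocneanu rigidity and Hodge theory. In degree zero, a relation between invariant vectors in large genus and topological boundary conditions appears in the physics literature, for example in \cite{DS}.

The proof of Theorem \ref{thmA:closed} has three steps. First, we prove homological stability with respect to the attachment of 3-dimensional $1$-handles. This follows the method of \cite{EVW}. The finiteness property which that method needs comes from playing the order of the symmetric group against the exponential growth of morphism spaces, a device which we learnt from Etingof and Penneys \cite{EP}.

Second, we show that the stable coinvariants form a symmetric tensor category. Deligne's theorem \cite{Del} then produces a boundary condition for the theory, in the form of an \'etale algebra $A$. The relation between such algebras and invariant correlators is familiar from \cite{FRS,KR}.

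Third, we show that every stable homology class can be absorbed by such a boundary condition. Very roughly, a small handle can be attached at any point of a surface, and in the stable range such handles behave like insertions of $A$. Since \'etale algebras do not deform, this holds at the level of chains. A surface filled with insertions of $A$ is computed by factorisation homology \cite{AF,BZBJ}, and carries a trivial action of the mapping class group. One difficulty is that handles only see the part of $A$ which is fixed by a finite group of automorphisms. We overcome it by using two copies of the surface, joined by tubes. Our lifting argument for \'etale algebras adapts one of Ramzi \cite{Ramzi} to a braided setting.

\subsection{Overview of this paper}

In \S\ref{sec:coinv} we introduce the algebra of coinvariants, and in \S\ref{sec:stab} we prove homological stability. The \'etale algebras are constructed in \S\ref{sec:etale}. In \S\ref{sec:fact} we set up factorisation homology and compute it for these algebras. The main results are proved in \S\ref{sec:main}.

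\subsection{Notations and conventions}

\subsubsection*{Categories}
We work over $\C$. Until \S\ref{subsec:cons}, we fix a modular tensor category $\cC$ with Gauss sums $p_+=p_-=p$, so that $\dim\cC=p^2$. We allow ind-objects without comment. An \emph{invariant} of an object $X$ is an element of $\Hom(\one,X)$. The category $\sVect$ has trivial twist, so its odd line $\Pi$ has dimension $-1$.

\subsubsection*{Surfaces}
All manifolds are oriented. The surface $\Sigma_{g,1}:\emptyset\to S^1$ has genus $g$ and one boundary circle. Its mapping class group relative to the boundary is $\Gamma_{g,1}$.

\subsubsection*{\'Etale algebras}
An algebra in a ribbon category is \emph{\'etale} if it is commutative and separable and has trivial twist. It is \emph{connected} if its invariants are one-dimensional.

\section{The algebra of coinvariants}\label{sec:coinv}

Let $Z$ be the once-extended oriented Reshetikhin--Turaev theory of $\cC$; see \cite{BDSV,LimB}, and \cite{BK,Tur} for the underlying modular functor. We use the following properties, in which $a$ runs over the simple objects of $\cC$.
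\begin{enumerate}
\item[(Z1)] We have $Z(S^1)=\cC$. The pair of pants, its half twist and the Dehn twist of the cylinder give the tensor product, the braiding and the twist. The two discs give $\one$ and $\Hom(\one,-)$. The $0$-handle and the $1$-handle give the unit and counit of the adjunction between them.
\item[(Z2)] The annulus $\emptyset\to S^1\sqcup S^1$ is sent to $\bigoplus_a a\boxtimes a^*$.
\item[(Z3)] The traces $[a]$ of the morphisms $\id_a$ form a basis of $Z(T^2)$, and some mapping class sends $[\one]$ to $p^{-1}\sum_a\dim(a)[a]$.
\end{enumerate}
A \emph{state} on a bordism $\Sigma:S\to S'$ is a morphism $X'\to Z(\Sigma)(X)$, where $X\in Z(S)$ and $X'\in Z(S')$.

\begin{defn}
A \emph{compression} $\Sigma\Rightarrow\Sigma'$ is a 3-dimensional bordism with corners which is a composite of mapping cylinders, $0$-handles and $1$-handles.
\end{defn}

\begin{lem}\label{lem:unique}
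If $\Sigma'$ is connected, then any two compressions $\Sigma\Rightarrow\Sigma'$ differ by a diffeomorphism of $\Sigma'$ relative to the boundary.
\end{lem}
\begin{proof}
Cancel all the $0$-handles, or all but one if $\Sigma$ is empty. Slide the $1$-handles until they consist of a fixed tree joining the components, together with trivial handles in a fixed disc. The number of trivial handles is determined by the Euler characteristics.
\end{proof}

\begin{defn}
Put $L_g=Z(\Sigma_{g,1})\in\cC$, so that $L_g=L_1^{\otimes g}$ and $V_g=\Hom(\one,L_g)$. Let $B_g$ be the coinvariants of $\Gamma_{g,1}$ on $L_g$, and let $L_g^0$ be the kernel of $L_g\to B_g$. Put
\[
B=\bigoplus_{g\ge0}B_g,\qquad M_k=\bigoplus_{g\ge0}H_k(\Gamma_{g,1};L_g).
\]
Let $t\in\Hom(\one,B_1)$ be the class of the solid torus.
\end{defn}

Gluing into a pair of pants makes $B$ a graded algebra, generated by $B_1$, and makes each $M_k$ a graded $B$-module. The braiding and the twist are realised by mapping classes, so $B$ is commutative with trivial twist. By Lemma \ref{lem:unique}, every compression $\Sigma_{g,1}\Rightarrow\Sigma_{g+1,1}$ induces multiplication by $t$ on $B_g$.

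\section{Homological stability}\label{sec:stab}

In this section, we show that $B$ is a finitely generated $\C[t]$-module, and deduce that the modules $M_k$ stabilise. We will use the following theorem here and in \S\ref{sec:etale}.

\begin{thm}[\cite{CST}]\label{thm:cst}
An algebra of finite length in a fusion category has a largest nilpotent ideal, and the quotient by this ideal is a finite product of simple algebras.
\end{thm}

\subsection{Finite generation}

\begin{lem}\label{lem:CH}
If $g\ge1$ and $y\in\Hom(\one,B_g)$, then $y$ is nilpotent in $B/tB$.
\end{lem}
\begin{proof}
The invariants of $B$ form a commutative ring, whose degree $g$ part is $(V_g)_{\Gamma_g}$. Cut $\Sigma_g$ along a non-separating curve, to obtain $\Sigma':S^1\to S^1$. A sum of nilpotent elements is nilpotent, so we may assume that $y$ is the trace of a state $y':a\to Z(\Sigma')(a)$ with $a$ simple.

Let $P$ be the connected bordism of genus zero from $n$ circles to $n$ circles. For $\sigma\in S_n$, take the $n$ cylinders realising $\sigma$, each with the state $\id_a$, and join them by $n-1$ one-handles. This gives a state on $P$. By Lemma \ref{lem:unique}, its class $[\sigma]$ in the coinvariants of the mapping class group of $P$ is well-defined.

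These coinvariants are a quotient of $\End(a^{\otimes n})$, whose dimension is at most $\FPdim(a)^{2n}$. Hence for large $n$ there is a non-trivial relation $\sum_\sigma c_\sigma[\sigma]=0$. After composing with a permutation, we may assume that $c_{1}\ne0$.

Now compose with $n$ copies of $y'$ and take the trace. This is a linear map to $\Hom(\one,B_{ng})$ which sends $[1]$ to $y^n$. If $\sigma\ne1$, then the closed surface obtained before attaching the $n-1$ handles has fewer than $n$ components. We may thus order the handles so that the last is attached to a connected surface, and so $[\sigma]$ is sent into $tB$. Therefore $y^n\in tB$.
\end{proof}

\begin{lem}\label{lem:null}
Let $Q$ be a graded commutative algebra in $\cC$ with $Q_0=\one$, generated by an object $Q_1$ of finite length. If every homogeneous invariant of positive degree is nilpotent, then $Q$ has finite length.
\end{lem}
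\begin{proof}
Suppose not. A graded ideal has finite colength exactly when it contains some $Q_n$. By Zorn's lemma, we may pass to a quotient of infinite length in which every non-zero graded ideal has finite colength. The hypothesis is inherited, since $\Hom(\one,-)$ is exact.

Consider the abelian category of graded $Q$-modules with pieces of finite length, modulo those which vanish in large degrees. Its morphisms are germs of module maps defined in large degrees. Each shift $Q(n)$ is a simple object of this category.

We claim that the $Q(n)$ with $n\ge0$ fall into finitely many isomorphism classes. Otherwise there is a simple $a\in\cC$ such that, for every $m$, we can find non-zero maps $f_i:a\to Q_{n_i}$ for $1\le i\le m$, with the $Q(n_i)$ pairwise non-isomorphic. The induced map $a\otimes Q\to\bigoplus_iQ(n_i)$ is then an epimorphism. Iterating, so is the map
\[
a^{\otimes m}\otimes Q\longrightarrow\bigoplus_{i_1,\ldots,i_m}Q(n_{i_1}+\cdots+n_{i_m})
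\]
whose components are the products $f_{i_1}\cdots f_{i_m}$. In particular, the $m!$ products $f_{\sigma(1)}\cdots f_{\sigma(m)}$ are linearly independent. By commutativity, each of them is the composite of $f_1\cdots f_m$ with a braid. Hence $m!\le\dim\End(a^{\otimes m})$, which is false for large $m$. This proves the claim.

We therefore have an isomorphism of modules $r:Q_{\ge N}\to Q_{\ge N+n}$ of degree $n$, for some $N$ and some $n>0$. The ungraded module $M=Q_{\ge N}/(r-1)Q_{\ge N}$ is non-zero and of finite length, and it satisfies $MQ_+=M$. So the image of $Q_+$ in the finite length algebra $Q/\mathrm{Ann}(M)$ is not nilpotent. By Theorem \ref{thm:cst}, $Q_+$ surjects onto a simple quotient algebra of $Q$. The unit of that algebra lifts to an invariant of $Q_+$ which is not nilpotent, a contradiction.
\end{proof}

For a graded $B$-module $M$, let $\delta(M)$ be the least $d\ge0$ such that $t:M_g\to M_{g+1}$ is an isomorphism for all $g\ge d$, or $\infty$ if there is none.

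\begin{prop}\label{prop:fg}
The number $b=\delta(B)$ is finite.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:CH} and \ref{lem:null}, $B/tB$ has finite length. Thus $B$ is a finitely generated graded $\C[t]$-module.
\end{proof}

\subsection{The stability theorem}

\begin{thm}\label{thm:stab}
We have $\delta(M_k)\le(b+4)(k+1)$ for all $k\ge0$.
\end{thm}
\begin{proof}
For a graded $B$-module $M$, define a complex $\mathcal K(M)$ by $\mathcal K_j(M)=M\otimes L_1^{\otimes(j+1)}$ for $j\ge-1$, where $L_1$ has genus grading $1$. The differential is $\sum_{i=0}^j(-1)^id_i$, where $d_i$ braids the $i$th factor to the front and multiplies it into $M$.

The group $\Gamma_{g,1}$ acts on the semi-simplicial set of destabilisations. The action is transitive on $j$-simplices, with stabiliser $\Gamma_{g-j-1,1}$, and the semi-simplicial set is $\frac{g-3}2$-connected \cite{HV}, \cite[\S5.6]{RWW}. Its face maps are given by braiding the handles. Taking coefficients in $L_g=L_{g-j-1}\otimes L_1^{\otimes(j+1)}$, we obtain a spectral sequence with
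\[
E^2_{j,q}=H_j(\mathcal K(M_q))_g,\qquad E^\infty_{j,q}=0\ \text{ for }\ j+q\le\tfrac{g-3}2 .
\]

We make two observations. First, let $s$ insert the solid torus state $\one\to L_1$ as the zeroth factor. A morphism out of $\one$ commutes with the braiding, so $d_0s=t$ and $d_{i+1}s=sd_i$. Thus $t$ is null-homotopic on $\mathcal K(M)$. It follows that
\begin{equation}\label{eq:kos}
H_j(\mathcal K(M))_g=0\qquad\text{for }g\ge\delta(M)+j+2,
\end{equation}
since in this range $t$ is an isomorphism on the three relevant terms of the complex.

Second, we have $H_{-1}(\mathcal K(M))=M/MB_+$. The map $M\otimes L_1\to M\otimes_BB_+$ is surjective and kills boundaries, so $H_0(\mathcal K(M))$ surjects onto $\Tor^B_1(M,\one)$. If these two homology objects vanish in genus at least $d$, then $M$ has a presentation by free modules generated in genus less than $d$. Hence $\delta(M)\le d+b$.

We now induct on $k$, the case $k=0$ being Proposition \ref{prop:fg}. Suppose that $g\ge(b+4)k+4$. The differentials hitting $E^2_{-1,k}$ and $E^2_{0,k}$ come from terms $E^2_{j,q}$ with $q<k$ and $j\le k+1-q$. These terms vanish by \eqref{eq:kos} and the inductive hypothesis. Since also $g\ge2k+3$, we get $E^2_{-1,k}=E^2_{0,k}=0$. The second observation gives $\delta(M_k)\le(b+4)k+4+b$.
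\end{proof}

\section{\'Etale algebras from stable coinvariants}\label{sec:etale}

We now study the coinvariants in large genus, allowing any number of boundary circles. They assemble into a symmetric tensor category, whose fibre functors give boundary conditions for $Z$.

\subsection{Separability idempotents}

Let $E$ be a connected \'etale algebra with multiplication $m$. It has a unique \emph{separability idempotent}. This is the invariant $e\in\Hom(\one,E\otimes E)$ with $m(e)=1$ on which the outer left and right actions of $E$ agree. We multiply invariants of $E\otimes E$ by nesting: $x\circ x'$ is the result of letting the two legs of $x$ act on the outside of $x'$.

\begin{lem}\label{lem:galois}
Let a finite group $G$ act faithfully on $E$, and put $e_\gamma=(\gamma\otimes\id)e$ for $\gamma\in G$. Then the $e_\gamma$ are orthogonal idempotents. The algebra $E^G$ is connected \'etale, with separability idempotent $\sum_\gamma e_\gamma$.
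\end{lem}
\begin{proof}
The scalar $\lambda=m(e_\gamma)$ satisfies $\lambda\gamma=\lambda\id_E$, so it vanishes for $\gamma\neq1$. Since $x\circ e=m(x)e$ for every $x$, we get
\[
e_{\gamma'}\circ e_\gamma=m(e_{\gamma^{-1}\gamma'})\,e_\gamma=\delta_{\gamma,\gamma'}\,e_\gamma .
\]
By uniqueness, $e$ is fixed by the diagonal action of $G$. Hence $\sum_\gamma e_\gamma$ is fixed by $G\times G$, and so is an invariant of $E^G\otimes E^G$. Its image under $m$ is $1$, and the two outer actions of $E^G$ on it agree.
\end{proof}

\subsection{The stable category}

\begin{constr}
Let $\cT$ be the following linear category. Its objects are pairs $(S,X)$, where $S$ is a closed 1-manifold and $X\in Z(S)$. Its morphisms are
\[
\Hom_\cT\big((S,X),(S',X')\big)=\colim_{\Sigma:S\to S'}\Hom\big(X',Z(\Sigma)(X)\big),
\]
where the colimit is over bordisms and compressions between them. Composition is by gluing, and disjoint union makes $\cT$ symmetric monoidal.

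Put $B(S)=\colim_{\Sigma:\emptyset\to S}Z(\Sigma)\in Z(S)$, so that $\Hom_\cT(\one,(S,X))=\Hom(X,B(S))$. Put $\Lambda=\End_\cT(\one)$.
\end{constr}

By Lemma \ref{lem:unique}, $B(S)$ is the colimit over the genus of the coinvariants for connected surfaces with boundary $S$. In particular, $B[t^{-1}]=B(S^1)[t^{\pm1}]$, and $B(S^1)$ has finite length by Proposition \ref{prop:fg}.

\begin{lem}\label{lem:T}
The category $\cT$ has the following properties.
\begin{enumerate}
\item It is rigid, and the dimension of $(S^1,a)$ is the class of the torus with the state $[a]$.
\item The object $(S^1,\one)$ is isomorphic to the unit.
\item Its morphism spaces are finite-dimensional, and $\dim\End_\cT(Y^{\otimes n})$ grows at most exponentially for every object $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
By (Z2), the two bent cylinders exhibit $(S^1,a^*)$ as a dual of $(S^1,a)$, which gives (1). The two discs give morphisms in both directions between $(S^1,\one)$ and the unit. By (Z1), their composites are related to identities by a $0$-handle and a $1$-handle respectively, which gives (2).

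For (3), note that a connected surface with $n\geq1$ boundary circles is the union of some $\Sigma_{g,1}$ and a planar surface. Therefore $\Hom(a_1\boxtimes\cdots\boxtimes a_n,B(\sqcup^nS^1))$ is a quotient of $\Hom(a_1\otimes\cdots\otimes a_n,B(S^1))$.
\end{proof}

By (2), the invariants of the commutative algebras $B(S^1)$ and $B(S^1\sqcup S^1)$ are both identified with the finite-dimensional commutative algebra $\Lambda$.

Write $\cC^s=\cC\boxtimes\sVect$, and extend $Z$ super-linearly. For $A\in\cC^s$, we regard $A^{\boxtimes S}$ as an object of $Z(S)\boxtimes\sVect$.

\begin{prop}\label{prop:A}
Let $\varepsilon$ be a primitive idempotent of $\Lambda$. There exist a connected \'etale algebra $A\in\cC^s$, a finite group $G$ acting faithfully on $A$, and $G$-equivariant maps
\[
\cor_\Sigma:Z(\Sigma)(A^{\boxtimes S})\longrightarrow A^{\boxtimes S'}
\]
for all bordisms $\Sigma:S\to S'$, with the following properties.
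\begin{enumerate}
\item The maps $\cor_\Sigma$ are compatible with gluing, disjoint unions and compressions. The disc and the pair of pants give the algebra structure of $A$.
\item Every local $A$-module in $\cC^s$ is a direct sum of copies of $A$ and $\Pi A$.
\item The algebras $K_1=A^G$ and $K_2=(A\boxtimes A)^G$ are connected \'etale algebras in $\cC$ and $\cC\boxtimes\cC$. The maps $\cor_\Sigma$ induce surjective algebra maps
\[
\varepsilon B(S^1)\longrightarrow K_1,\qquad\varepsilon B(S^1\sqcup S^1)\longrightarrow K_2
\]
with nilpotent kernels.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda\to\C$ be the character which is $1$ on $\varepsilon$, and take the Cauchy completion of $\cT\otimes_\Lambda\C$. It is rigid and symmetric, its unit has endomorphisms $\C$, and it has moderate growth by Lemma \ref{lem:T}. By \cite[Corollaries 1.7 and 1.8]{EP}, which rest on \cite{Del}, its quotient by negligible morphisms is the category $\mathrm{Rep}(G,z)$ of representations of an affine supergroup scheme $G$ on which an element $z\in G$ acts by parity. Let $F:\cT\to\sVect$ be the resulting symmetric monoidal functor.

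The functor $X\mapsto F(S^1,X)$ on $\cC^{\mathrm{op}}$ is represented by an object $A\in\cC^s$. Since $F$ is monoidal, $F(S,X)=\Hom(X,A^{\boxtimes S})$. Applying $F$ to the identity states on $\Sigma$ gives the maps $\cor_\Sigma$, and these satisfy (1). In particular, $A$ is a commutative algebra with trivial twist.

By Lemma \ref{lem:T}(2), we have $\Hom(\one,A)=\C$ and $\Hom(\Pi,A)=0$. The pairing $A\otimes A\to A\to\one$ is non-degenerate, because it comes from the evaluation maps in $\cT$. By Lemma \ref{lem:T}(1), the functional $\cor_{T^2}$ sends $[a]$ to the superdimension of the multiplicity space of $a$ in $A$. This functional is invariant under mapping classes, so (Z3) gives $\dim A=p\neq0$. Hence $A$ is a rigid algebra in the sense of \cite{KO}, and so is connected \'etale \cite[Example 3.3]{DMNO}.

To prove (2), regard $A$ as an algebra in the modular tensor category $\cC\boxtimes\mathcal Z(\sVect)$, which has global dimension $4p^2$. By \cite[Theorem 4.5]{KO}, its local modules there form a modular tensor category of global dimension $4p^2/(\dim A)^2=4$. The centraliser of the invertible object $\Pi A\not\cong A$ has dimension $2$ \cite{Mug}, so its only simple objects are $A$ and $\Pi A$. Every local module lying in $\cC^s$ belongs to this centraliser.

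The objects $(S^1,a)$ generate $\mathrm{Rep}(G,z)$, so $G$ acts faithfully on $A$, by algebra automorphisms. All derivations of $A$, even or odd, are inner by separability, and hence vanish by commutativity. Thus $G$ is a finite group. As it contains $z$, the algebras $K_1$ and $K_2$ are purely even. They are connected \'etale by Lemma \ref{lem:galois}.

The two maps in (3) are surjective because $\cT\to\mathrm{Rep}(G,z)$ is full. The invariants of each source form the local ring $\varepsilon\Lambda$. By Theorem \ref{thm:cst}, each source is therefore simple modulo its largest nilpotent ideal, and so this ideal is the kernel.
\end{proof}

\section{Factorisation homology}\label{sec:fact}

We now pass from homology to chains. We use the language of $\infty$-operads, following \cite{HA}.

\subsection{One sheet and two sheets}

Let $\Cob$ be the symmetric monoidal $\infty$-category whose objects are closed 1-manifolds, and whose mapping spaces are the moduli spaces of bordisms in which every component meets the outgoing boundary. Let $\cD(S)$ be the derived $\infty$-category of $Z(S)$. By semisimplicity, objects and homotopy classes of morphisms in $\cD(S)$ are determined by homology. Through mapping cylinders, $Z$ makes $S\mapsto\cD(S)$ a symmetric monoidal functor on $\Cob$.

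Let $\bR$ be the initial algebra over the $\infty$-operad $\Cob$ with values in these categories. It consists of objects $\bR(S)\in\cD(S)$ together with coherent gluing maps
\begin{equation}\label{eq:glue}
Z(W)\big(\bR(S_1)\boxtimes\cdots\boxtimes\bR(S_n)\big)\longrightarrow\bR(S)
\end{equation}
for bordisms $W:S_1\sqcup\cdots\sqcup S_n\to S$. By the formula for free algebras \cite[\S3.1.3]{HA}, $\bR(S)$ is the homotopy colimit of $Z(\Sigma)$ over the space of bordisms $\Sigma:\emptyset\to S$ in $\Cob$.

The framed little discs operad maps to $\Cob$, by sending a configuration of discs to its complement. Hence $\bR_1=\bR(S^1)$ is a framed $E_2$-algebra in $\cD(S^1)$, with $H_k(\bR_1)=M_k$. We may also precompose with the functor $W\mapsto W\sqcup W$. This makes $\bR_2=\bR(S^1\sqcup S^1)$ a framed $E_2$-algebra in $\cD(S^1\sqcup S^1)$, and \eqref{eq:glue} gives a map of algebras $\bR_1\boxtimes\bR_1\to\bR_2$.

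We refer to these two settings as \emph{one sheet} and \emph{two sheets}, and treat them together. In the second, $Z(W)$ is to be read as $Z(W\sqcup W)$. From now on, an \emph{algebra} is a connective framed $E_2$-algebra. Those concentrated in degree $0$ are the commutative algebras with trivial twist.

\begin{defn}
Let $\Sigma=\Sigma_{h,1}$ with $h\ge1$, and let $\Disc_{/\Sigma}$ be the $\infty$-category of finite disjoint unions of discs embedded in the interior of $\Sigma$. For an algebra $\bE$, put
\[
T_\Sigma(\bE)=\colim_{U\in\Disc_{/\Sigma}}Z(\Sigma\setminus U)\big(\bE^{\boxtimes\pi_0U}\big).
\]
\end{defn}

The group $\Gamma_{h,1}$ acts coherently on $T_\Sigma(\bE)$. Inserting discs in a collar of the boundary makes $T_\Sigma(\bE)$ an $\bE$-module, compatibly with this action. For $i=1,2$, the maps \eqref{eq:glue} give an equivariant map of modules
\begin{equation}\label{eq:gl}
T_\Sigma(\bR_i)\longrightarrow\bR_i,
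\end{equation}
with the trivial action on the target. For one sheet, its restriction to the term $U=\emptyset$ is the canonical map $L_h\to\bR_1$, which induces the inclusion $H_k(\Gamma_{h,1};L_h)\subset M_k$.

Write $\Sigma$ as a disc $U_0$, next to the boundary, with $2h$ bands attached. Let $U_n$ consist of $U_0$ together with $n$ discs placed one after another along each band.

\begin{lem}\label{lem:hoch}
The object $T_\Sigma(\bE)$ is the realisation of the simplicial object
\[
[n]\longmapsto Z(\Sigma\setminus U_n)\big(\bE^{\boxtimes\pi_0U_n}\big),
\]
whose face maps merge adjacent discs along the bands.
\end{lem}
\begin{proof}
This is excision \cite[Lemma 3.18]{AF} for the decomposition of $\Sigma$ into $U_0$ and the bands. The proof given there shows that certain functors between indexing categories are final, so it applies to any functor out of $\Disc_{/\Sigma}$. It yields a two-sided bar construction, which is the edgewise subdivision of the simplicial object above.
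\end{proof}

We call this the \emph{Hochschild complex}. For one sheet, its term in degree $0$ is $L_h\otimes\bE$. Taking diagonals of bisimplicial objects shows that $T_\Sigma(\bE\boxtimes\bE')\simeq T_\Sigma(\bE)\boxtimes T_\Sigma(\bE')$.

\subsection{Localisation and lifting}

\begin{lem}\label{lem:loc}
Let $\bE$ be an algebra and let $u$ be an invariant of $H_0(\bE)$. There is an initial algebra $\bE[u^{-1}]$ under $\bE$ in which $u$ is invertible. Its homology is $H_*(\bE)[u^{-1}]$, and the natural map
\[
T_\Sigma(\bE)\otimes_\bE\bE[u^{-1}]\longrightarrow T_\Sigma(\bE[u^{-1}])
\]
is an equivalence.
\end{lem}
\begin{proof}
Consider Ore localisation of associative algebras at invariants which are central in homology \cite[\S7.2.3]{HA}. It is characterised by a universal property, it has the expected homology, and it commutes with tensor products. By the additivity theorem \cite[Theorem 5.1.2.2]{HA}, it takes $E_2$-algebras to $E_2$-algebras. Being functorial, it also preserves framed structures. This proves the first two assertions.

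For the last, use the spectral sequence of the Hochschild complex. Its first page is the Hochschild complex $X_\bullet$ of the graded commutative algebra $H_*(\bE)$. This is a module over the simplicial ring $P_\bullet$, where $P_n$ is the polynomial ring with one variable $u_D$ for each disc $D$ of $U_n$. The two sides of our map correspond to inverting $u_{U_0}$ alone and to inverting every $u_D$. Both extensions of $P_\bullet$ are levelwise flat. They are weakly equivalent, since $\Sigma$ is connected and so all the $u_D$ are equal in $\pi_0P_\bullet$. Hence they remain weakly equivalent after tensoring with $X_\bullet$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\bE$ be an algebra, and let $H_0(\bE)\to Q$ be a surjection of commutative algebras with nilpotent kernel. For every \'etale algebra $K$, the space of algebra maps $K\to\bE$ is equivalent to the set of algebra maps $K\to Q$.
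\end{lem}
\begin{proof}
We first show that $\Map_{E_1}(J,\bE)\to\Map_{E_1}(J,Q)$ is an equivalence for every separable associative algebra $J$.

The map $\bE\to Q$ is the limit of a tower of square-zero extensions \cite[\S7.4.1]{HA}, given by the powers of the nilpotent ideal followed by the Postnikov tower. Each extension has fibre $N[j]$, where $j\geq0$ and $N$ is a subquotient of $H_j(\bE)$. The lifts of a given map across this extension are the null-homotopies of a point in the space of bimodule maps $\Omega_J\to N[j+1]$, where $\Omega_J=\ker(J\otimes J\to J)$; see \cite[Theorem 7.3.5.1]{HA}.

The category of $J$-bimodules is semisimple. So the only possibly non-zero homotopy group of this space is the group of derivations $J\to N$, and these are all inner. An inner derivation comes from an invariant of $N$. The left and right actions on $N$ are related by the braiding, since $H_*(\bE)$ is commutative, and therefore they agree on invariants. Thus every derivation vanishes, and the space of lifts is contractible.

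By additivity, an $E_2$-algebra is an associative algebra in the monoidal $\infty$-category of associative algebras. Hence $\Map_{E_2}(K,-)$ is naturally a limit of products of the spaces $\Map_{E_1}(K^{\otimes n},-)$. Each $K^{\otimes n}$ is separable, so $\Map_{E_2}(K,\bE)\simeq\Map_{E_2}(K,Q)$. Finally, the space of framed maps is the limit of these spaces over $BSO(2)$ \cite[\S5.4.2]{HA}.
\end{proof}

\subsection{The factorisation homology of an \'etale algebra}

Let $E$ be a connected \'etale algebra, possibly with an odd part. For an invariant $x$ of $E\otimes E$, define an endomorphism $O_j(x)$ of $Z(\Sigma\setminus U_0)(E)$ as follows. Use $x$ to create two discs in the $j$th band, and then merge them into $U_0$, travelling along the band in opposite directions.

The operators for different bands commute, because the multiplication of $E$ does not depend on the order of merging. The composite of two operators for the same band is the operator of the nested product. Put
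\[
\mathsf P_E=O_1(e)\cdots O_{2h}(e),
\]
where $e$ is the separability idempotent.

\begin{lem}\label{lem:discrete}
The object $T_\Sigma(E)$ is concentrated in degree $0$. It is the quotient of $Z(\Sigma\setminus U_0)(E)$ by the kernel of the idempotent $\mathsf P_E$.
\end{lem}
\begin{proof}
This is the usual computation of the Hochschild homology of a separable algebra. At the start of each band, insert $e$ and merge its first leg into $U_0$. This defines a map $s$ of degree $1$ on the Hochschild complex. The defining properties of $e$ give $ds+sd=\id$ in positive degrees, $ds=\id-\mathsf P_E$ in degree $0$, and $\mathsf P_Ed=0$.
\end{proof}

Now let $A$, $G$, $K_1$ and $K_2$ be as in Proposition \ref{prop:A}. We write $\cor:L_h\otimes A\to A$ for the map $\cor_{\Sigma\setminus U_0}$. It factors through $T_\Sigma(A)$, by Proposition \ref{prop:A}(1).

\begin{lem}\label{lem:trivial}
The group $\Gamma_{h,1}$ acts trivially on $T_\Sigma(A)$.
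\end{lem}
\begin{proof}
It suffices to consider the Dehn twist about a non-separating curve. Move the disc $U_0$ into an annulus around this curve. By (Z2), $T_\Sigma(A)$ is then a quotient of
\[
\bigoplus_aZ(W)\big((a\otimes A)\boxtimes a^*\big),
\]
where $W:S^1\sqcup S^1\to S^1$ is the complement of the annulus. The Dehn twist acts by the twist of $a\otimes A$.

A second disc in the annulus can be merged into $U_0$ either directly or after travelling once around the annulus. The two results agree in $T_\Sigma(A)$, and the journey acts by the double braiding of $a\otimes A$ with $A$. Hence we may replace the free module $a\otimes A$ by its largest local quotient. This has trivial twist, by Proposition \ref{prop:A}(2).
\end{proof}

\begin{lem}\label{lem:w}
There is an invariant $w$ of $L_h\otimes K_1$ which is fixed by $\Gamma_{h,1}$ and satisfies $\mathsf P_Aw=w$ and $\cor(w)=1$.
\end{lem}
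\begin{proof}
Multiplication by $e$ is a comultiplication $\Delta$, making $A$ a cocommutative Frobenius algebra. Using $\Delta$, the assignment $U\mapsto Z(\Sigma\setminus U)(A^{\boxtimes\pi_0U})$ also becomes a contravariant functor on $\Disc_{/\Sigma}$. By the duals of Lemmas \ref{lem:hoch} and \ref{lem:discrete}, its limit is the subobject of $L_h\otimes A$ cut out by the dual of the idempotent $\mathsf P_A$.

By the Frobenius relation, $O_j(e)$ and its dual are the same operator: each splits a disc off $U_0$ using $\Delta$, carries it along the $j$th band and merges it back. So the limit is the image of $\mathsf P_A$. This image is therefore preserved by $\Gamma_{h,1}$. It maps isomorphically onto $T_\Sigma(A)$, and so the action on it is trivial by Lemma \ref{lem:trivial}.

The map $\cor$ is surjective, since it restricts to the identity of $A$ on the state of a handlebody. Choose an invariant $w$ in the image of $\mathsf P_A$ with $\cor(w)=1$, and average it over $G$.
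\end{proof}

The next lemma is the reason for using two sheets. We regard $w$ as an equivariant map $\one\to T_\Sigma(K_1)$.

\begin{lem}\label{lem:kill}
The following composite is zero:
\[
L_h^0\boxtimes\one\xrightarrow{\ \id\boxtimes w\ }L_h\boxtimes T_\Sigma(K_1)=T_\Sigma(\one\boxtimes K_1)\longrightarrow T_\Sigma(K_2).
\]
\end{lem}
\begin{proof}
For $\rho=(\gamma_1,\ldots,\gamma_{2h})\in G^{2h}$, let $\mathsf P_\rho=\prod_jO_j(e_{\gamma_j})$, acting on $L_h\otimes A$. By Lemma \ref{lem:galois} these are orthogonal idempotents, and the trivial $\rho$ gives $\mathsf P_A$. Hence $\mathsf P_\rho w=0$ for every other $\rho$.

Lemma \ref{lem:galois}, applied to the diagonal action of $G$ on $A\boxtimes A$, shows that $\mathsf P_{K_2}$ is the restriction of $\sum_\rho\mathsf P_\rho\boxtimes\mathsf P_\rho$. Let $x:L_h^0\to L_h\otimes A$ be the map given by the unit of $A$. Then
\[
\mathsf P_{K_2}(x\boxtimes w)=\sum_\rho\mathsf P_\rho x\boxtimes\mathsf P_\rho w=\mathsf P_Ax\boxtimes w.
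\]
By Lemma \ref{lem:trivial}, $L_h^0$ maps to zero in $T_\Sigma(A)$, so $\mathsf P_Ax=0$. We conclude by Lemma \ref{lem:discrete}.
\end{proof}

\section{The stable cohomology}\label{sec:main}

\subsection{Absorbing stable classes}

Fix a primitive idempotent $\varepsilon\in\Lambda$. Choose a homogeneous invariant $u$ of $B$, divisible by $t$, whose image in $B[t^{-1}]$ is $\varepsilon$ times a power of $t$. Let $\tau$ be the invariant of $H_0(\bR_2)$ obtained by joining two discs with a $1$-handle. Let $u_1$ and $u_2$ be the images of $u$ on the two sheets, and put
\[
\oR_1=\bR_1[u^{-1}],\qquad\oR_2=\bR_2[(\tau u_1u_2)^{-1}].
\]
Thus $H_k(\oR_1)=\varepsilon M_k[t^{-1}]$, and there is a map of algebras $\oR_1\boxtimes\oR_1\to\oR_2$.

\begin{lem}\label{lem:sheets}
We have $H_0(\oR_2)=\varepsilon B(S^1\sqcup S^1)[\tau^{\pm1}]$. The map $H_k(\oR_1)\boxtimes\one\to H_k(\oR_2)$ given by the first sheet is injective for all $k$.
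\end{lem}
\begin{proof}
Multiplication by $\tau$ attaches a $1$-handle between the collars of the two boundary circles. It makes every surface connected, and afterwards raises the genus by one. So Lemma \ref{lem:unique} gives $H_0(\bR_2)[\tau^{-1}]=B(S^1\sqcup S^1)[\tau^{\pm1}]$. In this algebra, the class $t$ on either sheet equals $\tau$. Inverting $u_1$ and $u_2$ therefore amounts to projecting onto the $\varepsilon$ summand.

It remains to show that $M_k[t^{-1}]\boxtimes\one\to H_k(\bR_2)[\tau^{-1}]$ is injective. On connected surfaces, gluing a disc onto the second boundary circle induces a map back to $M_k$. For $n\ge1$, the composite of the first-sheet map, multiplication by $\tau^n$ and this capping map is multiplication by $t^{n-1}$.
\end{proof}

\begin{prop}\label{prop:key}
For all $h\ge1$ and $k\ge0$, the map $H_k(\Gamma_{h,1};L_h^0)\to M_k[t^{-1}]$ is zero.
\end{prop}
\begin{proof}
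The target is the direct sum of the objects $\varepsilon M_k[t^{-1}]$ over the primitive idempotents $\varepsilon$ of $\Lambda$. So it suffices to fix $\varepsilon$, and to show that the equivariant map $\alpha:L_h^0\to\oR_1$ is equivariantly null.

By Proposition \ref{prop:A}(3) and Lemma \ref{lem:sheets}, we have surjections
\[
H_0(\oR_1)\to K_1[t^{\pm1}],\qquad H_0(\oR_2)\to K_2[\tau^{\pm1}]
\]
with nilpotent kernels. By Lemma \ref{lem:lift}, the inclusions of the constants lift to maps of algebras $K_1\to\oR_1$ and $K_2\to\oR_2$. By Lemma \ref{lem:loc}, the maps \eqref{eq:gl} extend to equivariant maps $T_\Sigma(\oR_i)\to\oR_i$. We obtain the following diagram of objects with $\Gamma_{h,1}$-action.
\[
\begin{tikzcd}[column sep=small]
L_h^0\boxtimes\one\arrow[r]&T_\Sigma(\one\boxtimes K_1)\arrow[r]\arrow[d]&T_\Sigma(\oR_1\boxtimes\oR_1)\arrow[r]\arrow[d]&\oR_1\boxtimes\oR_1\arrow[d]\\
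&T_\Sigma(K_2)\arrow[r]&T_\Sigma(\oR_2)\arrow[r]&\oR_2
\end{tikzcd}
\]
The right square commutes by the coherence of \eqref{eq:glue}. The left square commutes by the uniqueness in Lemma \ref{lem:lift}, since the two maps $\one\boxtimes K_1\to\oR_2$ both lift the inclusion into $K_2[\tau^{\pm1}]$.

The top row is $\alpha\boxtimes\omega$, where $\omega$ is the composite $\one\xrightarrow{w}T_\Sigma(K_1)\to T_\Sigma(\oR_1)\to\oR_1$. The map $L_h^0\boxtimes\one\to T_\Sigma(K_2)$ is zero by Lemma \ref{lem:kill}. Its source and target are concentrated in degree $0$, so it is equivariantly null. Hence the product $\alpha\cdot\omega$ in $\oR_2$ is equivariantly null.

Each $\oR_i$ has trivial action and is the sum of its shifted homology objects. So $\alpha$ and $\omega$ are given by components
\[
\alpha_k\in H^k\big(\Gamma_{h,1};\Hom(L_h^0,H_k(\oR_1))\big),\qquad\omega_k\in H^k\big(\Gamma_{h,1};\Hom(\one,H_k(\oR_1))\big),
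\]
and their product is the cup product. The image of $\omega_0$ in $K_1[t^{\pm1}]$ is $\cor(w)t^h=t^h$, so $\omega_0$ is invertible.

Suppose that $\alpha_j=0$ for all $j<k$. Then the degree $k$ component of $\alpha\cdot\omega$ is $\alpha_k\cdot\omega_0$, and so the image of $\alpha_k$ with coefficients in $H_k(\oR_2)$ vanishes. The injection of Lemma \ref{lem:sheets} is split, by semisimplicity. Thus $\alpha_k=0$, and we conclude by induction.
\end{proof}

\begin{thm}\label{thm:boundary}
For $g\ge(b+4)(k+1)$, the natural map
\[
H_k(\Gamma_{g,1};L_g)\longrightarrow H_k(\Gamma_{g,1};\C)\otimes B_g
\]
is an isomorphism in $\cC$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:stab} to $\cC$ and to the trivial modular tensor category. It shows that, in the stated range, both sides agree with their colimits along $t$. So it suffices to prove that the map of colimits is an isomorphism. This is a map of $B(S^1)$-modules with target $H_k(\Gamma_{\infty};\C)\otimes B(S^1)$.

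An element of its kernel is represented, in some genus $h$, by a class whose image in $H_k(\Gamma_{h,1};B_h)$ is zero. Such a class comes from $H_k(\Gamma_{h,1};L_h^0)$, and so vanishes in the colimit by Proposition \ref{prop:key}. This proves injectivity.

For surjectivity, take $h$ large, and let $X$ be the image in $B(S^1)$ of the largest subobject of $L_h$ on which $\Gamma_{h,1}$ acts trivially. The image of our map contains $H_k(\Gamma_\infty;\C)\otimes X$. So it suffices to show that $X$ generates the unit ideal.

For each $\varepsilon$, the vector $w$ of Lemma \ref{lem:w} is fixed by $\Gamma_{h,1}$ and has $\cor(w)\ne0$. Hence $X$ has non-zero image in the simple algebra $K_1$. As $\varepsilon B(S^1)\to K_1$ has nilpotent kernel, $\varepsilon X$ generates $\varepsilon B(S^1)$.
\end{proof}

\begin{thm}\label{thm:closed}
Let $c=2(b+4)$. For $g\ge c(k+1)$ we have $H^k(\Gamma_g;V_g/V_g^{\Gamma_g})=0$, and the map
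\[
H^k(\Gamma_g;\C)\otimes V_g^{\Gamma_g}\longrightarrow H^k(\Gamma_g;V_g)
\]
is an isomorphism.
\end{thm}
\begin{proof}
Let $W=\Hom(\one,L_g^0)$, which is the kernel of $V_g\to(V_g)_{\Gamma_g}$. Since $g\ge(b+4)(k+2)$, Theorem \ref{thm:boundary} and the long exact sequence give $H_j(\Gamma_{g,1};W)=0$ for $j\le k$.

The group $\Gamma_{g,1}$ is a central extension by $\mathbb Z$ of the mapping class group $\Gamma_g^1$ of the surface with a marked point. By the Gysin sequence and induction on $j$, we get $H_j(\Gamma_g^1;W)=0$ for $j\le k$. The map $B\Gamma_g^1\to B\Gamma_g$ is a surface bundle whose fibre has non-zero Euler characteristic. By the transfer, it is surjective on homology with coefficients in $W$. Hence $H_j(\Gamma_g;W)=0$ for $j\le k$.

Apply this to the surface with its orientation reversed, whose state space is $V_g^*$, and dualise. We obtain $H^j(\Gamma_g;V_g/V_g^{\Gamma_g})=0$ for $j\le k$. The second assertion follows from the long exact sequence.
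\end{proof}

Together with \cite{Harer,MW}, this proves Theorem \ref{thmA:closed}.

\begin{rk}
Suppose that $\cC\boxtimes\sVect$ contains no connected \'etale algebra satisfying Proposition \ref{prop:A}(2). Then $\Lambda=0$, and so $H^k(\Gamma_g;V_g)$ vanishes altogether for $g\ge c(k+1)$.
\end{rk}

\subsection{Consequences}\label{subsec:cons}

We now let $\cC$ be any modular tensor category over $\C$. Let $\widetilde\Gamma_g$ be the central extension of $\Gamma_g$ by $\mathbb Z$ obtained by restricting the half-signature bordism bicategory. It acts linearly on $V_g$, and the generator of $\mathbb Z$ acts by the anomaly \cite{LimA,LimB}.

\begin{corollary}\label{cor:half}
There is a constant $c$ such that $H^k(\widetilde\Gamma_g;\C)\otimes V_g^{\widetilde\Gamma_g}\to H^k(\widetilde\Gamma_g;V_g)$ is an isomorphism for $g\ge c(k+1)$.
\end{corollary}
\begin{proof}
If the anomaly is not $1$, then a central element acts by a scalar other than $1$, and both sides vanish. Otherwise, the Gysin sequence carries the vanishing statement of Theorem \ref{thm:closed} from $\Gamma_g$ to $\widetilde\Gamma_g$.
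\end{proof}

\begin{corollary}\label{cor:rigid}
There is a constant $c$ such that
\[
H^k(\Gamma_g;\End V_g)\cong H^k(\Gamma_g;\C)\otimes(\End V_g)^{\Gamma_g}\qquad\text{for }g\ge c(k+1).
\]
In particular, for $g\geq2c$ we have $H^1(\Gamma_g;\End V_g)=0$, and the conjugacy class of $\Gamma_g\to PGL(V_g)$ is open in the representation variety.
\end{corollary}
\begin{proof}
The category $\cC\boxtimes\cC^{\mathrm{rev}}$ has anomaly $1$, and its state space is $\End V_g$ \cite{Tur}. Apply Theorem \ref{thm:closed}, and recall that $H^1(\Gamma_g;\C)=0$. The Lie algebra of $PGL(V_g)$ is a direct summand of $\End V_g$, so the last assertion follows from Weil's criterion.
\end{proof}

\begin{corollary}\label{cor:covers}
Let $G$ be a finite group. There is a constant $c$ such that, for $g\ge c(k+1)$ and every $\rho:\pi_1(\Sigma_g)\to G$, the map $H^k(\Gamma_g;\C)\to H^k(\Gamma_\rho;\C)$ is an isomorphism.
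\end{corollary}
\begin{proof}
The Drinfeld centre of $\mathbf{Vect}_G$ has anomaly $1$, and its state space is the permutation representation on $\Hom(\pi_1(\Sigma_g),G)/G$ \cite{FQ}. The isomorphism of Theorem \ref{thm:closed} splits as a direct sum over the orbits of $\Gamma_g$. By Shapiro's lemma, the summand for the orbit of $\rho$ is the stated map.
\end{proof}

\begin{thebibliography}{BDSV15}

\bibitem[AF15]{AF} D. Ayala and J. Francis. Factorization homology of topological manifolds. \emph{J. Topol.} 8 (2015).

\bibitem[BDSV15]{BDSV} B. Bartlett, C. L. Douglas, C. J. Schommer-Pries and J. Vicary. Modular categories as representations of the 3-dimensional bordism 2-category. arXiv:1509.06811.

\bibitem[BK01]{BK} B. Bakalov and A. Kirillov, Jr. \emph{Lectures on Tensor Categories and Modular Functors}. American Mathematical Society, 2001.

\bibitem[BZBJ18]{BZBJ} D. Ben-Zvi, A. Brochier and D. Jordan. Integrating quantum groups over surfaces. \emph{J. Topol.} 11 (2018).

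\bibitem[CST25]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer. Simple algebras and exact module categories. arXiv:2501.06629.

\bibitem[Del02]{Del} P. Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.} 2 (2002).

\bibitem[DMNO13]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik. The Witt group of non-degenerate braided fusion categories. \emph{J. Reine Angew. Math.} 677 (2013).

\bibitem[DS24]{DS} A. Dymarsky and A. Shapere. TQFT gravity and ensemble holography. Preprint, 2024.

\bibitem[DT06]{DT} N. M. Dunfield and W. P. Thurston. Finite covers of random 3-manifolds. \emph{Invent. Math.} 166 (2006).

\bibitem[ENO05]{ENO} P. Etingof, D. Nikshych and V. Ostrik. On fusion categories. \emph{Ann. of Math.} 162 (2005).

\bibitem[EP24]{EP} P. Etingof and D. Penneys. Rigidity of non-negligible objects of moderate growth in braided categories. arXiv:2412.17681.

\bibitem[EVW16]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland. Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} 183 (2016).

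\bibitem[FQ93]{FQ} D. S. Freed and F. Quinn. Chern--Simons theory with finite gauge group. \emph{Comm. Math. Phys.} 156 (1993).

\bibitem[FRS02]{FRS} J. Fuchs, I. Runkel and C. Schweigert. TFT construction of RCFT correlators I: partition functions. \emph{Nuclear Phys. B} 646 (2002).

\bibitem[God25]{God} P. Godfard. Rigidity of quantum representations of mapping class groups via Ocneanu rigidity. Preprint, 2025.

\bibitem[GRW10]{GRW} S. Galatius and O. Randal-Williams. Monoids of moduli spaces of manifolds. \emph{Geom. Topol.} 14 (2010).

\bibitem[Har85]{Harer} J. L. Harer. Stability of the homology of the mapping class groups of orientable surfaces. \emph{Ann. of Math.} 121 (1985).

\bibitem[HV17]{HV} A. Hatcher and K. Vogtmann. Tethers and homology stability for surfaces. \emph{Algebr. Geom. Topol.} 17 (2017).

\bibitem[KO02]{KO} A. Kirillov, Jr. and V. Ostrik. On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories. \emph{Adv. Math.} 171 (2002).

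\bibitem[KR09]{KR} L. Kong and I. Runkel. Cardy algebras and sewing constraints, I. \emph{Comm. Math. Phys.} 292 (2009).

\bibitem[Lim26a]{LimA} G. Lim. The half-signature extension of the 3D bordism bicategory and its representations. arXiv:2608.25680.

\bibitem[Lim26b]{LimB} G. Lim. All once-extended 3D TQFTs are Reshetikhin--Turaev theories. arXiv:2608.26068.

\bibitem[LL25]{LL} A. Landesman and I. Levy. Homological stability for Hurwitz spaces and applications. Preprint, 2025.

\bibitem[Loo96]{Loo} E. Looijenga. Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map. \emph{J. Algebraic Geom.} 5 (1996).

\bibitem[Lur17]{HA} J. Lurie. \emph{Higher Algebra}. 2017.

\bibitem[M\"ug03]{Mug} M. M\"uger. On the structure of modular categories. \emph{Proc. London Math. Soc.} 87 (2003).

\bibitem[MW07]{MW} I. Madsen and M. Weiss. The stable moduli space of Riemann surfaces: Mumford's conjecture. \emph{Ann. of Math.} 165 (2007).

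\bibitem[Put22]{PutLevel} A. Putman. The stable cohomology of the moduli space of curves with level structures. Preprint, 2022.

\bibitem[Put23]{PutPartial} A. Putman. Partial Torelli groups and homological stability. \emph{Algebr. Geom. Topol.} 23 (2023).

\bibitem[Ram23]{Ramzi} M. Ramzi. Separability in homotopical algebra. Preprint, 2023.

\bibitem[RWW17]{RWW} O. Randal-Williams and N. Wahl. Homological stability for automorphism groups. \emph{Adv. Math.} 318 (2017).

\bibitem[Tur94]{Tur} V. G. Turaev. \emph{Quantum Invariants of Knots and 3-Manifolds}. De Gruyter, 1994.

\end{thebibliography}

\end{document}
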